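\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[lmargin=3.2cm,rmargin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{question}{Question}

\newcommand\ff{\mathbb{F}}
\newcommand\qq{\mathbb{Q}}
\newcommand\zz{\mathbb{Z}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fu{\mathfrak{u}}
\newcommand\bs{\mathbf{s}}
\newcommand\one{\mathbf{1}}
\newcommand\sD{\mathsf{D}}
\newcommand\sM{\mathsf{M}}
\newcommand\sN{\mathsf{N}}
\newcommand\sP{\mathsf{P}}
\newcommand\CF{\mathit{CF}}
\newcommand\HF{\mathit{HF}}
\newcommand\CFL{\mathit{CFL}}
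\newcommand\HFL{\mathit{HFL}}
\newcommand\CFK{\mathit{CFK}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\ind{ind}

\title{On correction terms and genus two mutation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kronheimer and Mrowka's concordance invariant $s^\sharp$ is expected to be an instanton counterpart of the Ozsv\'ath--Szab\'o invariants $\tau$ and $\nu$. Baldwin and Sivek conjectured that $\tau$ is unchanged by genus two mutation. We prove this, with the usual coefficients $\ff_2$, as a consequence of a theorem about three-manifolds: genus two mutation preserves every correction term of every rational homology sphere. In particular, genus two mutant knots have stably equivalent knot Floer complexes.

The proof has two parts. The four maps associated to a crossing change generate a three-dimensional Calabi--Yau algebra, and a trace identity over this algebra produces maps between the Floer complexes of mutant two-component links. A rational homology cobordism then turns an arbitrary pair of genus two mutants into large surgeries on such a pair of links.
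\end{abstract}

\maketitle

\section{Introduction}

Kronheimer and Mrowka \cite{KM} used singular instantons to define a concordance invariant $s^\sharp$, modelled on Rasmussen's $s$. Working with immersed cobordisms, such as those traced out by crossing changes, Gong \cite{Gong} showed that $s^\sharp$ differs from $s$, and split it as $s^\sharp_++s^\sharp_-$. The invariant is now thought to belong with those of Heegaard Floer theory. Daemi, Imori, Sato, Scaduto and Taniguchi \cite{DISST} conjecture that $s^\sharp_+$ is the invariant $\nu$, and that the additive part of $s^\sharp/2$ agrees both with $\tau$ and with the invariant $\tau^\sharp$ of framed instanton homology.

Baldwin and Sivek \cite{BS} conjectured that $\tau$ and $\tau^\sharp$ cannot detect the following operation.

\begin{defn}
Let $F$ be a closed oriented surface of genus two in an oriented three-manifold $Y$, and let $\sigma$ be its hyperelliptic involution. The \emph{genus two mutant} $Y^\sigma$ is obtained by cutting $Y$ along $F$ and regluing by $\sigma$. If $Y=S^3$, then $Y^\sigma\cong S^3$ by \cite{DGST}, so a knot $K$ disjoint from $F$ gives a new knot $K^\sigma\subset S^3$.
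\end{defn}

In this paper we prove the Heegaard Floer half of their conjecture, and a more general statement about three-manifolds. All Floer groups have coefficients in $\ff=\ff_2$. If $Y$ is a rational homology sphere, then $F$ separates, and conjugating on one side of $F$ gives a canonical bijection $\fs\mapsto\fs^\sigma$ between the spin$^c$ structures of $Y$ and $Y^\sigma$; see Section \ref{sec:spinc}. We will show the following about the correction terms of \cite{OSd}.

\begin{thm}\label{thm:main}
Let $Y$ be a rational homology sphere and $Y^\sigma$ a genus two mutant of $Y$. For every spin$^c$ structure $\fs$ on $Y$,
\[d(Y^\sigma,\fs^\sigma)=d(Y,\fs).\]
\end{thm}

This includes regluing along a torus by $-1$, as one sees by adding a trivial handle to the torus. For knots, it has the following consequence.

\begin{thm}\label{thm:knots}
Let $K^\sigma$ be a genus two mutant of a knot $K\subset S^3$. Then $\CFK^\infty(K)$ and $\CFK^\infty(K^\sigma)$ are stably equivalent, that is, filtered homotopy equivalent after adding acyclic summands. In particular, $K$ and $K^\sigma$ have the same $\tau$, $\nu$, $\nu^+$, $\varepsilon$ and $\Upsilon$.
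\end{thm}

We also obtain a statement about branched covers. A Conway mutation is \emph{positive} if it does not require reversing the orientation of the tangle.

\begin{cor}\label{cor:covers}
Knots related by a positive Conway mutation have three-fold cyclic branched covers with the same correction terms.
\end{cor}

Genus two mutation was introduced by Ruberman \cite{Rub}, who showed that it preserves hyperbolic volume. Kirk \cite{Kirk} showed that it preserves the Casson invariant, and Theorem \ref{thm:main} is the analogue of his theorem for $d$. The earlier invariance results in Heegaard Floer theory concern two special cases. Hanselman, Rasmussen and Watson \cite{HRW} proved that regluing along a torus by $-1$ preserves the rank of $\widehat{\HF}$. Zibrowius \cite{Zib} proved that Conway mutation preserves $\delta$-graded $\widehat{\HFL}$, and Lambert-Cole \cite{LC} found families of Conway mutants with equal $\tau$. Zibrowius's theorem fails for general genus two mutations, by examples of Moore and Starkston \cite{MS}. Baldwin and Sivek derived their conjecture from a conjecture about the ranks of Floer groups. Our argument does not pass through ranks.

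The main step in the proof is a statement about links. By a \emph{tangle} we mean a pair of disjoint oriented arcs $T$, properly embedded in a rational homology three-ball $B$, such that each arc is zero in $H_1(B,\partial B)$. Let $\rho$ be the half-turn of $\partial B$ that exchanges the two ends of each arc. Suppose that $(B',T')$ is a second tangle, and that $L=T'\cup T$ is an oriented link with two components. Regluing by $\rho$ and reversing the orientation of $T$ gives a link $L^\rho\subset B'\cup_\rho B$. We write $d(L,\fu,\bs)$ for the top Maslov grading of a non-torsion class of link Floer homology in spin$^c$ structure $\fu$ and Alexander grading $\bs$.

\begin{thm}\label{thm:links}
For all spin$^c$ structures $\fu'$ on $B'$ and $\fu$ on $B$, and all $\bs$,
\[d(L,\fu'\#\fu,\bs)=d(L^\rho,\fu'\#\bar\fu,\bs).\]
\end{thm}

To prove this, we regard a tangle as a module over the algebra of crossing change maps, and compare mutation with the conjugation symmetry. The idea of making this comparison through a bimodule comes from \cite{HRW,Zib}, which treat the hat theory. In our setting the bimodule has the homology of the identity bimodule, but need not be equivalent to it. Proposition \ref{prop:trace} shows that no such bimodule can move the non-torsion classes.

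Theorem \ref{thm:links} controls only large surgeries, since the correction terms of other surgeries depend on more than the link Floer complex. In Section \ref{sec:genus2} we remove this restriction by inserting cable spaces next to $F$.

The characteristic of $\ff$ is used in an essential way. We do not prove the corresponding statements over $\qq$, or for the instanton invariants $\tau^\sharp$ and $s^\sharp$.

\section{Background}

\subsection{Link Floer complexes}\label{sec:HFL}

Let $L=L_1\cup L_2\subset Y$ be an oriented link with null-homologous components, and let $\fu$ be a torsion spin$^c$ structure. A Heegaard diagram with basepoints $w_j,z_j$ on $L_j$ gives a finitely generated free complex $\CFL(L,\fu)$ over
\[\cR=\ff[U_1,V_1,U_2,V_2],\]
where $U_j$ and $V_j$ record multiplicities at $w_j$ and $z_j$; see \cite{OSlink,Zlink}. Its homology $\HFL(L,\fu)$ is a module over $\cO=\cR/(U_1V_1+U_2V_2)$. We put $U=U_1V_1$, and call a class \emph{torsion} if a power of $U$ kills it.

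Setting $V_1=V_2=1$ gives $\CF^-(Y,\fu)$, and a homogeneous class is non-torsion exactly when its image in $\HF^\infty(Y,\fu)$ is non-zero. If $Y$ is a rational homology sphere, then $\HFL(L,\fu)[U^{-1}]$ is free of rank one over $\cO[U^{-1}]$.

There are four ways to keep one basepoint on each component, which we list in the order $ww,zz,wz,zw$. Each gives an absolute Maslov grading, normalized so that the top class of $\HF^-(\#^kS^1\times S^2)$ has grading zero. Thus our complexes are graded by $\qq^4$. The differential has degree $-\one=(-1,-1,-1,-1)$, and
\begin{align*}
\deg U_1&=(-2,0,-2,0),&\deg V_1&=(0,-2,0,-2),\\
\deg U_2&=(-2,0,0,-2),&\deg V_2&=(0,-2,-2,0).
\end{align*}
This carries the same information as the usual Maslov grading, which is the first coordinate, together with the Alexander gradings $A_1,A_2$. If the linking number is zero, degree $0$ means that all three of these vanish. We write $\{\eta\}$ for raising degrees by $\eta$.

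We will also meet diagrams with a second pair of basepoints on each $L_j$. We give this pair a new variable $\bar U_j$ and the old variable $V_j$. By the quasi-stabilization formula \cite{MO,Zlink}, the complex is then the iterated cone of the $U_j+\bar U_j$. So its homology is
\begin{equation}\label{eq:stab}
\HFL(L,\fu)\{\eta\},\qquad \eta=\tfrac12(\deg V_1+\deg V_2),
\end{equation}
with $\bar U_j$ acting as $U_j$.

Finally, we recall the adjunction inequality \cite{OSnorm,Juh}. Let $Y$ be a rational homology sphere, and let $G_i$ be a Seifert surface for $L_i$, punctured where it meets the other component. Then $\widehat{\HFL}(L)$ is supported where
\begin{equation}\label{eq:adj}
2|A_i|\le 1+\chi_-(G_i).
\end{equation}
Here $\chi_-$ is the sum of $\max(-\chi,0)$ over the components.

\subsection{Surgery}

Let $Y$ be a rational homology sphere, and let $\Lambda$ be the linking matrix of an integral framing of $L$. The spin$^c$ structures on the trace of the surgery are indexed by pairs $(\fu,\bs)$. Here $\fu$ is the restriction to $Y$, and $c_1$ evaluates on the capped Seifert surfaces as $2\bs-\Lambda(1,1)^T$. We write $[\fu,\bs]$ for the restriction to the surgery $Y_\Lambda(L)$. With suitable sign conventions, adding the class of a curve $x\subset Y\setminus L$ adds $x$ to $\fu$ and adds the linking numbers of $x$ to $\bs$.

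We need a version of the large surgery theorem with an explicit bound.

\begin{lemma}\label{lem:large}
Suppose that $\widehat{\HFL}(L)$ is supported where $|A_i|\le n_i$, and that
\[\Lambda_{ii}-|\Lambda_{12}|-|s_i|>n_i\qquad(i=1,2).\]
Then $d(Y_\Lambda(L),[\fu,\bs])-d(L,\fu,\bs)$ depends only on $\Lambda$ and $\bs$.
\end{lemma}

\begin{proof}
We use the link surgery formula of Manolescu and Ozsv\'ath \cite{MO}; see \cite{Zsurg} for general ambient manifolds. Let $A_{\bs}$ be the part of $\CFL(L,\fu)$ in Alexander grading $\bs$. Multiplication by $V_i$ or $U_i$ gives natural maps to the limits in which $s_i=+\infty$ or $-\infty$.

The formula expresses the completion of $\CF^-(Y_\Lambda(L),[\fu,\bs])$ as a direct product over the cells of the square tiling of the plane. The vertex $k\in\zz^2$ carries $A_{\bs+\Lambda k}$, with a grading shift determined by $\Lambda$ and $\bs+\Lambda k$. Edges and faces carry the limits in which one or both coordinates are infinite. The differential maps a cell to the cells containing it. Up to homotopy equivalence, its component into the adjacent cell in the negative (respectively positive) $i$th direction is the natural map sending $s_i$ to $+\infty$ (respectively $-\infty$).

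The map sending $s_i$ to $\pm\infty$ is a quasi-isomorphism when $\pm s_i>n_i$, as one sees in a reduced model of $\CFL$. Let $C_r$ be the quotient complex on the cells of $[-r,r]^2$. If $r\ge1$, then at each vertex of this box with $k_i=\pm r$ we have $\pm(\bs+\Lambda k)_i>n_i$. So the cells on the two vertical sides cancel against their inward neighbours, and then so do the remaining cells on the two horizontal sides. Thus each surjection $C_r\to C_{r-1}$ is a quasi-isomorphism. The whole complex is the inverse limit of the $C_r$, so it is quasi-isomorphic to $C_0=A_{\bs}$.
\end{proof}

\subsection{Mutation of spin$^c$ structures}\label{sec:spinc}

Let $Y=M'\cup_FM$ be a rational homology sphere, with $F$ of genus two. The involution $\sigma$ acts as $-1$ on $H_1(F)$. It preserves every spin structure on $F$ and every isotopy class of unoriented simple closed curves.

The restriction to $F$ of a spin$^c$ structure $\fs$ has $c_1=0$, so we may identify it with the one induced by a spin structure $\xi$. A lift of $\sigma$ to $\xi$ then gives an isomorphism $\sigma^*\bar\fs|_F\to\fs|_F$. Changing the identification by $u\in H^1(F;\zz)$ changes the homotopy class of this isomorphism by $u+\sigma^*u=0$. Changing $\xi$ by a real line bundle changes it by a $2$-torsion element of $H^1(F;\zz)$, which is again zero. We define $\fs^\sigma$ by using this isomorphism to glue $\fs|_{M'}$ to $\bar\fs|_M$.

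The bijection $\fs\mapsto\fs^\sigma$ is determined by the following two properties, where the first is needed for only one spin structure.
\begin{itemize}
\item[(S1)] If $\fs$ comes from a spin structure, then $\fs^\sigma$ comes from the spin structure with the same restrictions to $M'$ and $M$.
\item[(S2)] For $x'\in H_1(M')$ and $x\in H_1(M)$, we have $(\fs+x'+x)^\sigma=\fs^\sigma+x'-x$.
\end{itemize}
The same construction applies to a cobordism separated by $F\times[0,1]$, and it commutes with restriction to the ends.

\section{The algebra of a crossing change}

This section is purely algebraic. Modules and bimodules are differential graded, and tensor products and $\Hom$ are derived. A module is \emph{perfect} if it is quasi-isomorphic to a finite iterated cone of shifted finitely generated projective modules.

\subsection{The algebra and its resolution}

Grade $S=\ff[a_1,a_2,b_1,b_2]$ by giving the four variables $-2$ times the four standard basis vectors of $\qq^4$. Let $S_k$ be the span of the monomials whose degree in the $a$'s exceeds their degree in the $b$'s by $k$. We identify $\cO$ with $S_0$ by
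\[U_1=a_1b_1,\qquad V_1=a_2b_2,\qquad U_2=a_1b_2,\qquad V_2=a_2b_1.\]

\begin{defn}
Let $\cA$ be the algebra with two idempotents $e_0,e_1$, with $e_j\cA e_i=S_{j-i}$, with multiplication induced from $S$, and with zero differential. We call $a_1,a_2,b_1,b_2$ its \emph{arrows}.
\end{defn}

This is the non-commutative resolution of the conifold \cite{VdB,Sz}. It is finite over $\cO$, hence Noetherian. Its relations are the cyclic derivatives of
\[\Phi=a_1b_1a_2b_2+a_1b_2a_2b_1.\]
Below, a sum over $xpyq$ is a sum over the ways of writing a cyclic rotation of one of the two words of $\Phi$ in this form, where $x,y$ are arrows and $p,q$ are possibly empty words.

For $c\in\ff e_0\oplus\ff e_1$, let $\sD_c$ be the projective bimodule with generators $v_i$ and $t_i$ at each idempotent, and with generators $\dot x$ parallel to, and $x^*$ opposite to, each arrow $x$. Their degrees are
\[\deg v_i=0,\qquad\deg\dot x=\deg x+\one,\qquad\deg x^*=-\deg x,\qquad\deg t_i=\one.\]
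With $v=v_0+v_1$ and $t=t_0+t_1$, the differential is
\begin{equation}\label{eq:Dc}
\partial v=0,\quad\partial\dot x=xv+vx,\quad\partial x^*=\sum_{xpyq}p\,\dot y\,q,\quad\partial t=\sum_x(xx^*+x^*x)+cv.
\end{equation}
In the third formula, $x$ is fixed. When $c=0$, this is the standard self-dual complex of a potential \cite{Gin}. We check that it is exact in characteristic two.

\begin{lemma}\label{lem:res}
The complex $\sD_0$ is a bimodule resolution of $\cA$ of length three. For every $c$, the bimodule $H(\sD_c)$ is isomorphic to $\cA$, and is generated by $v$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, it suffices to check exactness after tensoring on the right with each simple module. At $e_0$, we get the sum over $k=0,1$ of the complexes
\[0\to S_k\to S_{k-1}^2\to S_{k-1}^2\to S_k.\]
This is the Koszul complex of $(b_1,b_2)$ spliced with that of $(a_1,a_2)$ at $S_{k-2}$. The cokernel of the first Koszul complex is $S_{k-2}\cap\ff[a_1,a_2]=0$. The cokernel of the second is $S_k\cap\ff[b_1,b_2]$, which is $\ff$ for $k=0$ and zero for $k=1$. This is as required, and the case of $e_1$ is symmetric. The second statement follows by filtering $\sD_c$ by the degree in the resolution.
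\end{proof}

In particular, $\cA$ has finite global dimension, so every module with finitely generated homology is perfect.

\begin{lemma}\label{lem:map}
Let $\sP$ be a bimodule whose homology vanishes in every degree with a positive coordinate. Suppose that its homology in degree $0$ is spanned by classes $v_i\in e_iH(\sP)e_i$, whose sum commutes with each arrow. Then for some $c$ there is a bimodule map $\sD_c\to\sP$ of degree $0$ taking $v_i$ to $v_i$.
\end{lemma}

\begin{proof}
Send the generators $v_i$ to representing cycles, and $\dot x$ to a primitive of $xv+vx$. The image of $\partial x^*$ is a cycle of degree $-\deg x-\one$. One coordinate of this degree is $1$, so the cycle has a primitive, to which we send $x^*$. The image of $\sum(xx^*+x^*x)$ is now a cycle of degree $0$, so it is homologous to $cv$ for some $c$. For this $c$, the map extends over $t$.
\end{proof}

\subsection{A trace identity}

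We call a bimodule $\sD$ a \emph{twisted diagonal} if $H(\sD)\cong\cA$ as a graded bimodule. It is then quasi-isomorphic to $\cA$ as a left module and as a right module. Hence twisted diagonals are closed under tensor product, and $\Hom_{\cA}(\sD,\cA)$ is a twisted diagonal inverse to $\sD$. By Lemmas \ref{lem:res} and \ref{lem:map}, every twisted diagonal is quasi-isomorphic to some $\sD_c$.

\begin{propn}\label{prop:trace}
Let $\sD$ be a twisted diagonal, and let $\sM$ be a perfect right module whose homology is not torsion. Then there is a morphism $\sM\to\sM\otimes_{\cA}\sD$ of degree $0$ in the derived category which is non-zero on homology modulo torsion.
\end{propn}

\begin{proof}
Let $\sD_c$ be inverse to $\sD$. It suffices to find a morphism $\sM\otimes\sD_c\to\sM$ with the same property, since we may then tensor it with $\sD$. We may assume that $\sM$ is finite-dimensional in each degree. We write operators on $\sM$ on the right, so that $\cA$ maps to the graded algebra $\End\sM$ of $\ff$-linear operators. Let $\End_f\sM$ be the ideal of operators of finite rank. The trace identifies
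\[\Hom_{\cA}(\sM\otimes\sD_c,\sM)=\Hom_{\cA\text{-}\cA}(\sD_c,\End\sM)\]
with the graded dual of the complex $Q=\sD_c\otimes_{\cA\text{-}\cA}\End_f\sM$.

Choose a homogeneous cycle $m\in\sM e_i$ whose class is not torsion. Choose a linear functional $\phi$, supported on $\sM e_i$ in the degree of $m$, such that $\phi(m)=1$ and $\phi$ vanishes on all cycles whose class is torsion. The operator $\pi:m'\mapsto\phi(m')m$ is a chain map of rank one, so $v\otimes\pi$ is a cycle of $Q$. Its pairing with a morphism $f$ is $\phi(f(m\otimes v))$. Thus it suffices to show that $v\otimes\pi$ is not a boundary.

Suppose that it is the boundary of
\[t\otimes g+\sum_xx^*\otimes g_x+\sum_x\dot x\otimes h_x+v\otimes k.\]
All of these operators have finite rank, and $g$ has degree $0$ and commutes with the idempotents. By \eqref{eq:Dc},
\begin{gather}
[\partial,g]=0,\qquad[\partial,g_x]=[g,x],\qquad[\partial,h_y]=\sum_{xpyq}q\,g_x\,p,\label{eq:first}\\
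cg+\pi=[\partial,k]+\sum_y[y,h_y].\label{eq:second}
\end{gather}
Taking the trace of \eqref{eq:second} gives $\tr(cg)=\tr\pi=1$.

Now multiply \eqref{eq:second} by $g$ and take the trace again. We have $\tr(g[\partial,k])=0$, because $g$ is a chain map. By \eqref{eq:first},
\[\sum_y\tr(g[y,h_y])=\sum_y\tr([\partial,g_y]h_y)=\sum_y\tr(g_y[\partial,h_y])=\sum_{xpyq}\tr(g_y\,q\,g_x\,p).\]
The terms for $xpyq$ and $yqxp$ are equal. They are distinct terms, since no arrow is repeated in a word of $\Phi$. So the sum is zero, and
\[\tr(cg^2)=\tr(g\pi)=\phi(mg).\]
By \eqref{eq:first}, the map that $g$ induces on $H(\sM)$ is $\cA$-linear. Its image is a finite-dimensional graded submodule, so it is torsion, and $\phi(mg)=0$.

But $c$ is an idempotent commuting with $g$, so in characteristic two
\[\tr(cg^2)=\tr\big((cg)^2\big)=\tr(cg)^2=1.\]
This is a contradiction.
\end{proof}

\section{Constructing maps between mutant links}

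For a tangle $(B,T)$, let $D(T)\subset-B\cup_\rho B$ be the link obtained from the usual double $-T\cup T$ by mutating the second half. It has two components and linking number zero. Most of this section is devoted to the following statement.

\begin{propn}\label{prop:double}
For every spin$^c$ structure $\fu$ on $B$, the module $\HFL(D(T),\fu\#\bar\fu)$ contains a non-torsion class of degree $0$.
\end{propn}

\subsection{Heegaard diagrams}

Fix a sphere with four basepoints $w_1,z_1,w_2,z_2$. Let $c_0$ and $c_1$ be two curves, each separating $\{w_1,z_1\}$ from $\{w_2,z_2\}$, which meet in four points and cut off one bigon around each basepoint. They describe two trivial tangles that differ by a crossing change.

Attach $g$ tubes to the sphere to get a surface $\Sigma$, and let $\gamma$ be the set of their belt circles. For suitable $g$, the tangle $(B,T)$ is described by a system $\beta$ of $g+1$ curves on $\Sigma$. This means that $B$ is the $\beta$-handlebody with two-handles attached along $\gamma$, and that $T$ consists of the trivial arcs joining $w_j$ to $z_j$ in the handlebody. Put $\delta_i=c_i\cup\gamma$. Then $(\Sigma,\delta_i,\beta)$ is a diagram of a two-component closure of $T$ in $Y_0=B\cup B^3$.

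Let $\bar\Sigma$ be the mirror image of $\Sigma$. Its basepoints $\bar w_j,\bar z_j$ have variables $\bar U_j,V_j$. Join the two spheres by a tube with belt circle $\kappa$. For systems $\zeta,\zeta'$ on $\Sigma$, put
\[\zeta*\zeta'=\zeta\cup\kappa\cup\bar\zeta'.\]
We need one more system on $\Sigma\#\bar\Sigma$. Join each basepoint to its mirror image by four parallel arcs through the tube. To these arcs, apply a braid which is supported in a disk around the basepoints of $\Sigma$ and represents $\rho$ on the sphere. The new arcs join $z_j$ to $\bar w_j$ and $w_j$ to $\bar z_j$. Let $\alpha$ consist of $\gamma$, $\bar\gamma$, and circles around three of the new arcs. The Maslov index two boundary degenerations of $\alpha$ and of $\zeta*\zeta'$ have the same total weight $\sum_j(U_j+\bar U_j)V_j$, so these systems have well-defined Floer complexes.

We always use the summand of $\CF(\delta_i,\beta)$ belonging to $\fu$, and the summand with the same generators in $\CF(\beta,\delta_i)=\CF(\bar\delta_i,\bar\beta)$. In the mirrored diagram, these generators belong to the spin$^c$ structure $\bar\fu$ on $-Y_0$, by conjugation symmetry. On summands $S^1\times S^2$ we use the torsion spin$^c$ structure.

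The diagram $(\alpha,\beta*\beta)$ glues $(B,T)$ to its mirror image by $\rho$. The result is the link $D(T^r)$, where $T^r$ is $T$ with its orientation reversed, in the spin$^c$ structure $\bar\fu\#\fu$. Since $T$ and $\fu$ are arbitrary, \eqref{eq:stab} reduces Proposition \ref{prop:double} to finding a non-torsion class of degree $\eta$ in $\HF(\alpha,\beta*\beta)$.

\subsection{Polygons}

We use small Hamiltonian translates of all these systems. We only count polygons for which, on each of $\Sigma$ and $\bar\Sigma$, the sides on translates of $\beta$ are consecutive. After we discard one type of basepoint on each component, $\delta_0$ and $\delta_1$ become handleslide equivalent, and so do $\alpha$ and $\delta_0*\delta_0$. The four-manifold of such a polygon on $\Sigma$ is therefore obtained from $Y_0\times[0,1]$, or from a one-handlebody, by removing one-handlebodies. The same holds for each summand in the case of $\Sigma\#\bar\Sigma$. It follows that our choices at the corners determine the spin$^c$ structure of the polygon, compatibly with breaking, and that the polygon map $m_k$ has degree $(k-2)\one$.

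The counts are finite. Indeed, we may arrange that all components of the complement of each system have the same area. Since $b_1(B)=0$, every periodic domain is a rational combination of such components and of thin domains between translates. Its area is thus proportional to its total multiplicity at the basepoints, which gives admissibility.

The next lemma is proved in \cite{Zgraph} for $k\le2$, and versions for higher polygons appear in \cite{MO,HHSZ}. We recall the argument, in the cylindrical setting of \cite{Lip}.

\begin{lemma}\label{lem:tube}
Consider finitely many systems as above on a possibly disconnected surface. Attach a tube, and add a translate of its belt circle to each system, so that any two translates meet in two points $\theta^\pm$. If both necks of the tube are sufficiently long, then
\[m_k(x_1\theta^+,\dots,x_k\theta^+)=m_k(x_1,\dots,x_k)\,\theta^+.\]
\end{lemma}

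\begin{proof}
Pinching the necks splits a class of polygons into a class $\psi$ on the original surface and a class $\psi_0$ on a sphere. These have the same multiplicities $n_p,n_{p'}$ at the two nodes. We have $\ind\psi_0=2n_p+2n_{p'}+\epsilon$, where $\epsilon$ is $0$ or $1$ according as the output is $\theta^+$ or $\theta^-$. So the total index, which must be $2-k$, is $\ind\psi+\epsilon$.

If the class has representatives for arbitrarily long necks, then $\psi$ has a broken representative. By transversality, $\ind\psi\ge2-k$, unless $k=1$ and $\psi$ is constant. The exceptional case gives two small bigons, which cancel. Otherwise $\epsilon=0$, and the limit is an unbroken rigid polygon.

By gluing, this polygon contributes the number of holomorphic maps from its underlying disk to the sphere, in the class $\psi_0$, with prescribed preimages of the two nodes. Modulo two, this number is independent of the conformal structure and of the prescribed points. Moving one point to the boundary splits off a hemisphere, which is counted once, as in \cite[Section 6]{OSlink}. When no points remain, the number is the coefficient of $\theta^+$ in a product of copies of $\theta^+$, which is $1$.
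\end{proof}

We now collect the structure that we need.

\begin{propn}\label{prop:package}
There are a dg algebra $\cE$ over $\cR$, a right module $\sM$, a left module $\sN$ and a bimodule $\sP$, with
\begin{align*}
e_j\cE e_i&\simeq\CF(c_i,c_j),&\sM e_i&\simeq\CF(\delta_i,\beta),\\
e_j\sP e_i&\simeq\CF(\alpha,\delta_j*\delta_i),&\sN&\simeq\Hom_{\cR}(\sM,\cR)\{-\one\}.
\end{align*}
The ring $\cR$ acts on $\sP$ by $U_j,V_j$ on the left and by $\bar U_j,V_j$ on the right. There is also a chain map of degree $0$,
\[\Xi:\sM\otimes_{\cE}\sP\otimes_{\cE}\sN\to\CF(\alpha,\beta*\beta),\]
which is linear for the action of $\cR$ on $\sM$. For homology classes $m,p,n$, the class $\Xi(m\otimes p\otimes n)$ is the triangle product of $p$ with $m\theta^+n\in\HF(\delta_j*\delta_i,\beta*\beta)$.
\end{propn}

\begin{proof}
Choose infinitely many translates of $\delta_0,\delta_1$ and $\beta$ in general position. Order them so that the translates of $\delta_0$ and $\delta_1$ alternate and precede those of $\beta$. Polygon counts make them into a directed $A_\infty$-category. Invert the top classes between translates of the same system, and call the result $\cF$. These classes act by quasi-isomorphisms, so the Floer complexes keep their homology; see \cite[Section 3]{GPS1} for this construction, which is due to Abouzaid and Seidel.

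Define $\cF'$ in the same way, with the translates of $\beta$ placed first. Reflection identifies its opposite with the corresponding category on $\bar\Sigma$. The modules $\sM=\CF(-,\beta)$ and $\sN=\CF(\beta,-)$ over the $\delta_i$ count the same polygons, with input and output exchanged. The two degrees of a generator add up to $-\one$. So $\sN=\Hom_{\cR}(\sM,\cR)\{-\one\}$.

Let $\cG$ be the analogous category on $\Sigma\sqcup\bar\Sigma$, whose objects are translates of the systems $\zeta\sqcup\bar\zeta'$. We apply the usual construction of the K\"unneth functor \cite{GPS2}. Count pairs of strips, one over each component, up to simultaneous translation and weighted by the basepoints. Both edges may have corners. On the first edge, the corners of the two strips must occur at the same heights; on the second edge, they are unrelated. At an end of a one-dimensional moduli space, either the pair breaks, or corners collide on the first edge, or corners of one strip collide on the second edge. Boundary degenerations on the two edges have equal weights and cancel. So these counts define a module $\mathsf K$ over $\cG$ on the first edge, and over $\cF$ and $\cF'$ on the second. For fixed $\zeta,\zeta'$ on the second edge, it is the Yoneda module of $\zeta\sqcup\bar\zeta'$.

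Now apply Lemma \ref{lem:tube} twice. For the tubes $\gamma$, it embeds the endomorphism algebra $\cE$ of $c_0\oplus c_1$ in that of $\delta_0\oplus\delta_1$. For the tube $\kappa$, it shows that $\zeta\sqcup\bar\zeta'\mapsto\CF(\alpha,\zeta*\zeta')$ is a module over $\cG$.

The lemma applies to finitely many translates at a time, so we make these choices for an increasing sequence of finite sets of translates. Each structure map is a homogeneous map between fixed, finitely generated free modules, so it has only finitely many possible values. Along a diagonal subsequence, every structure map is eventually constant. The limiting maps satisfy all the relations, and we use them before inverting the top classes.

We obtain a bimodule $\mathsf B=\mathsf K\otimes_{\cG}\CF(\alpha,-)$ over $\cF$ and $\cF'$, with $\mathsf B(\zeta,\zeta')\simeq\CF(\alpha,\zeta*\zeta')$ by Yoneda's lemma. Pass to dg models. We take $\sP$ to be the restriction of $\mathsf B$ to $\cE$, and $\Xi$ to be the action map. A pair of classes $(m,n)$ acts on $\mathsf K$ as the morphism $m\otimes n$ of $\cG$, which gives the last statement.
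\end{proof}

\begin{lemma}\label{lem:formal}
We have $H(\cE)\cong\cA$ as graded $\cR$-algebras, and $\cE$ is quasi-isomorphic to $\cA$ as a dg algebra over $\ff$. The bimodule $\cE^!=\Hom_{\cR}(\cE,\cR)\{-\one\}$ is a twisted diagonal.
\end{lemma}

\begin{proof}
The diagram $(c_i,c_i)$ describes the unlink. Its complex is the cone of $U_1V_1+U_2V_2$, with homology $S_0$. The other two diagrams describe the two Hopf links. Their complexes are the cones of
\[\begin{pmatrix}U_1&U_2\\V_2&V_1\end{pmatrix}\]
and of its transpose: the four small bigons give the entries, and the other bigons cancel in pairs. The cokernels are $S_1$ and $S_{-1}$, and we number the curves so that $\HF(c_0,c_1)=S_1$. The degrees agree with those in $S$, since each of the four specializations to $\HF^-(S^3)$ has its generator in grading zero.

When $V_1=V_2=1$, the curves become isotopic, and non-zero homogeneous classes become non-zero elements of $\ff[U]$. So the product of two composable such classes is non-zero. Each $S_k$ has dimension at most one in each degree, and therefore the product is that of $\cA$.

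The obstructions to formality lie in the Hochschild groups $HH^k(\cA,\cA)$ for $k\ge3$, in internal degree $(k-2)\one$. The first of these vanishes because $\cA$ lies in even degrees. The others vanish by Lemma \ref{lem:res}.

The shifted dual of $\CF(c_i,c_j)$ is $\CF(c_j,c_i)$, so $H(\cE^!)\cong\cA$ as a graded $\cR$-module, compatibly with the idempotents. Each arrow divides a variable of $\cR$, so it acts injectively between the appropriate summands, on either side. As before, this determines the bimodule structure.
\end{proof}

We use this quasi-isomorphism to regard $\cE$-modules as $\cA$-modules. We do not claim that it is $\cR$-linear at the chain level.

\begin{proof}[Proof of Proposition \ref{prop:double}]
The half-turn $\rho$ preserves $c_0$ and $c_1$ up to isotopy. So $(\alpha,\delta_j*\delta_i)$ describes the same oriented link as $(c_i,c_j)$, placed in a ball in $\#^{2g}S^1\times S^2$. By \eqref{eq:stab},
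\[H(\sP)\cong\big(\cA\otimes\textstyle\bigwedge^*\ff^{2g}\big)\{\eta\}\]
as a graded module over either copy of $\cR$, where the exterior generators have degree $-\one$. Let $v_0,v_1$ be the two generators in degree $\eta$, and let $v=v_0+v_1$. For an arrow $x$, the classes $xv$ and $vx$ are non-zero, since $x$ divides a variable of $\cR$. They lie in the same one-dimensional graded piece, so they are equal. Lemma \ref{lem:map} now gives a map $\sD_c\{\eta\}\to\sP$. Composing with $\Xi$, we get a map of degree $\eta$,
\[\Xi':H(\sM\otimes\sD_c\otimes\sN)\to\HF(\alpha,\beta*\beta),\]
which is linear for the action of $\cR$ on $\sM$.

The homology of $\sM$ is finitely generated, so $\sM$ is perfect. By adjunction, $\sN\simeq\Hom_{\cE}(\sM,\cE^!)$. Hence
\[\sM\otimes\sD_c\otimes\sN\simeq\Hom_{\cE}(\sM,\ \sM\otimes\sD_c\otimes\cE^!).\]
Proposition \ref{prop:trace}, applied to $\sD_c\otimes\cE^!$, gives a class $f$ of degree $0$ in this complex. It is non-torsion, because it acts non-trivially on homology modulo torsion. It remains to show that $\Xi'(f)$ is non-torsion.

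Choose homogeneous non-torsion classes $m\in H(\sM)e_0$ and $n\in e_0H(\sN)$. After inverting $U$, the arrows become invertible, and each $H(\sM)e_i$ has rank one. So $m$ gives a quasi-isomorphism $e_0\cE[U^{-1}]\to\sM[U^{-1}]$. It follows that
\[H(\sM\otimes\sD_c\otimes\sN)[U^{-1}]\cong e_0H(\sN)[U^{-1}]\]
is free of rank one over $\cO[U^{-1}]$, with generator $m\otimes v_0\otimes n$. The class $f$ is a monomial, hence a unit, times this generator.

So we only need $\Xi(m\otimes v_0\otimes n)$ to be non-torsion. When $V_1=V_2=1$, the class $v_0$ becomes the top generator between the handleslide equivalent systems $\alpha$ and $\delta_0*\delta_0$. Multiplication by it is an isomorphism. The class $m\theta^+n$ is non-zero in $\HF^\infty(Y_0\#-Y_0)$, by the connected sum formula. This completes the proof.
\end{proof}

\subsection{The inequality from a pair of pants}

\begin{proof}[Proof of Theorem \ref{thm:links}]
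Take the product of the four-pointed sphere with a triangle. Along its three edges, attach the products of an interval with $(B',T')$, with $(B,T)$, and with the mutant of $(B,T)$. The result is a cobordism $W$ from $L\sqcup D(T)$ to $L^\rho$. It has $b_1(W)=b_2(W)=0$, and its surface consists of two pairs of pants. Give $W$ the spin$^c$ structure that restricts to $\fu'$, $\fu$ and $\bar\fu$ on the three pieces. Divide each pair of pants along its seams into a $w$-hexagon and a $z$-hexagon.

Zemke's functor \cite{Zlink} gives a map
\[\HFL(L,\fu'\#\fu)\otimes_{\cR}\HFL(D(T),\fu\#\bar\fu)\to\HFL(L^\rho,\fu'\#\bar\fu).\]
It is homogeneous. It preserves both Alexander gradings by the formula of \cite{Zgr}, since $b_2(W)=0$ and the two hexagons have the same Euler characteristic.

When $V_1=V_2=1$, this map becomes the graph cobordism map of two disjoint tripods \cite{Zlink,Zgraph}. The generators of $\HF^\infty$ at the two inputs are free stabilizations at $w_2$. These stabilizations cap off two legs of the second tripod, which may then be erased. What remains is the connected sum isomorphism, followed by the map of a rational homology cobordism and by a free stabilization. This composite preserves the Maslov grading, and is an isomorphism on $\HF^\infty$ by \cite{OSd}.

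Inserting the class of Proposition \ref{prop:double} therefore gives a grading-preserving map from $\HFL(L,\fu'\#\fu)$ to $\HFL(L^\rho,\fu'\#\bar\fu)$ which takes non-torsion classes to non-torsion classes. Hence
\[d(L,\fu'\#\fu,\bs)\le d(L^\rho,\fu'\#\bar\fu,\bs).\]
Mutating a second time gives the opposite inequality.
\end{proof}

\section{Genus two mutation}\label{sec:genus2}

Let $Y=M'\cup_FM$ be a rational homology sphere. By a \emph{standard basis} we mean a decomposition $F=F_1\#F_2$ into tori, together with curves $\mu_i,\lambda_i$ on $F_i$ that meet once. We orient these curves as a meridian and longitude would be oriented if $M$ were a knot exterior.

\subsection{From surfaces to tangles}

We first treat a special homological situation.

\begin{lemma}\label{lem:tangles}
Suppose that there are a standard basis and a symmetric matrix $\Lambda$ of even integers such that
\[\lambda_i=0\ \text{ in }H_1(M),\qquad\lambda_i+\sum_j\Lambda_{ij}\mu_j=0\ \text{ in }H_1(M').\]
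Form $B$ and $B'$ by attaching two-handles to $M$ and $M'$ along $\mu_1,\mu_2$, and let $T$ and $T'$ be the cocores. Then these are tangles, and $Y$ and $Y^\sigma$ are the surgeries with matrix $\Lambda$ on $L=T'\cup T$ and on $L^\r
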